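\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unions of spherical sets of uniqueness]{Bary's Union Theorem Fails for Spherically Convergent Trigonometric Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subset of $\T^d$ is a set of uniqueness if the only trigonometric series whose spherical partial sums tend to zero outside it is the zero series. For $d=1$, Bary proved that countable unions of closed sets of uniqueness are sets of uniqueness. We show that this is false in every dimension $d\ge2$, already for two disjoint compact sets of measure zero. When $d=2$, one of the two sets is a convergent sequence.

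We also prove that the union theorem remains true for closed sets which either carry no pseudofunction or lie on a smooth hypersurface of non-vanishing Gaussian curvature. In particular, countable unions of spheres are sets of uniqueness.

The main tools are Connes' inequality for lattice points on spheres, a local form of Bourgain's uniqueness theorem, of which we give a short proof, and the focusing of conical waves on their axis.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sets of uniqueness and their unions}

Let $\T^d=\R^d/\Z^d$ and $e(t)=e^{2\pi i t}$. To an arbitrary family of complex numbers $(c_k)_{k\in\Z^d}$ we associate the spherical partial sums and their maximal function,
\begin{equation*}
    S_R(x)=\sum_{|k|\le R}c_k\,e(k\cdot x),\qquad S^*(x)=\sup_{R\ge0}|S_R(x)|.
\end{equation*}
A set $E\subset\T^d$ is a \emph{set of uniqueness} if
\begin{equation*}
    \lim_{R\to\infty}S_R(x)=0\ \text{ for all }x\notin E\quad\implies\quad c_k=0\ \text{ for all }k\in\Z^d.
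\end{equation*}
Otherwise it is a \emph{set of multiplicity}. Subsets of sets of uniqueness are clearly sets of uniqueness. The problem studied here is whether the union of two, or of countably many, \emph{closed} sets of uniqueness is again a set of uniqueness.

\subsection{State of the art}

In dimension one the situation is classical, see \cite{KL,Zyg}.
\begin{itemize}
    \item Countable sets are sets of uniqueness (Cantor, Young), while some compact null sets are sets of multiplicity (Menshov).
    \smallskip
    \item A closed set is a set of uniqueness if and only if it carries no nonzero \emph{pseudofunction}, that is, no nonzero distribution whose Fourier coefficients tend to zero.
    \smallskip
    \item A countable union of closed sets of uniqueness is a set of uniqueness. This is Bary's theorem \cite{Bary}.
\end{itemize}

For $d\ge2$, the following sets are known to be sets of uniqueness.
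\begin{itemize}
    \item The empty set. For $d=2$ this follows from the work of Shapiro \cite{Sha57} and Cooke \cite{Cooke}. For $d\ge3$ it is a theorem of Bourgain \cite{Bou}, which relies on a result of Connes \cite{Connes}.
    \smallskip
    \item Singletons, by Ash and Wang \cite{AW00}.
    \smallskip
    \item Countable sets, and the higher-dimensional analogues of the $H^J$ sets of Rajchman and Piatetski-Shapiro, again by Ash and Wang \cite{AW02}. See also Shapiro \cite{Sha72} for $d=2$.
\end{itemize}

We refer to \cite{AW07} for a survey. To our knowledge, it has remained open whether Bary's theorem holds in any dimension $d\ge2$, even for two sets of which one is countable.

\subsection{Broader context}

The one-dimensional theory rests on Riemann's localization principle: the Fourier series of a pseudofunction converges to zero away from its support. Spherical sums do not obey this principle. A singularity placed on a sphere can make them diverge at the center, an effect known as the Pinsky phenomenon \cite{PST}. This alone does not decide the union problem, since a given set carries many distributions, and one can usually choose among them so as to avoid divergence at a given point. What has to be found is a set for which \emph{every} nonzero choice diverges somewhere on a fixed small set, while \emph{some} choice converges at all remaining points of the complement.

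\subsection{Failure of the union theorem}

We write points of $\T^d$ as $x=(x',y)\in\T^2\times\T^{d-2}$, the variable $y$ being absent if $d=2$. Consider the convergent sequence
\begin{equation}\label{eq:Z}
    Z=\{0\}\cup\bigl\{(1/j,\exp(-j)):j\in\Z,\ j\ge200\bigr\}\subset\T^2.
\end{equation}

\begin{theorem}[Failure of Bary's theorem]\label{thm:main}
    Let $d\ge2$ and $E'=Z\times\T^{d-2}$. There is a compact set $E\subset\T^d$ of measure zero, disjoint from $E'$, such that $E$ and $E'$ are sets of uniqueness, whereas $E\cup E'$ is a set of multiplicity. More precisely, $E$ carries a probability measure whose spherical Fourier sums tend to zero at every point outside $E\cup E'$.
\end{theorem}

The proof occupies Sections~\ref{sec:waves} and~\ref{sec:example}. For $d=2$, the set $E$ avoids many thin annuli centered at the points of $Z$. A circular wave of frequency $\lambda$ is amplified by $\lambda^{1/2}$ at its center, and this forces divergence on $Z$. Elsewhere, its partial sums are $O(\lambda^{1/6})$, by the classical estimate in the Gauss circle problem. The width of the annuli is chosen to exploit the gap between these two exponents. For $d\ge3$, circles are replaced by cones.

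\subsection{Sufficient conditions}

The union theorem survives under stronger assumptions on the individual sets.

\begin{theorem}[A union theorem]\label{thm:union}
    Let $d\ge2$ and let $(E_j)_{j\ge1}$ be closed subsets of $\T^d$. Assume that each $E_j$ satisfies one of the following conditions:
    \begin{enumerate}
        \item $E_j$ carries no nonzero pseudofunction;
        \item $E_j$ is contained in an embedded smooth hypersurface whose Gaussian curvature vanishes nowhere.
    \end{enumerate}
    Then $\bigcup_jE_j$ is a set of uniqueness.
\end{theorem}

This is proved in Sections~\ref{sec:support} and~\ref{sec:union}. We do not use Bourgain's theorem, so that the argument includes a proof of it, based on Connes' inequality and elementary potential theory.

\subsection{Notations}

\begin{itemize}
    \item $X\lesssim Y$ means $X\le CY$, with $C$ independent of the frequencies, radii and indices of summation under consideration. In decay estimates, $M$ is an arbitrarily large exponent, on which $C$ may depend.
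    \item For a distribution $T$ on $\T^d$, we write $S_RT$ for the spherical sums of its Fourier series. The pairing with test functions is $\langle T,g\rangle=\sum_k\widehat T(k)\widehat g(-k)$. On Euclidean spaces, $\widehat g(\xi)=\int g(x)e(-x\cdot\xi)\dd x$.
    \item Balls are open. Objects on $\T^d$ are identified with periodic objects on $\R^d$, and small balls of $\T^d$ with balls of $\R^d$.
\end{itemize}

\section{Perspectives}

\subsection{Implications}

\subsubsection{Pseudofunctions}
The set $E'$ carries no nonzero pseudofunction (see Section~\ref{sec:example}) and lies at positive distance from $E$. Hence $E$ and $E\cup E'$ carry the same pseudofunctions. For $d\ge2$, one therefore cannot decide whether a closed set is a set of uniqueness from the pseudofunctions that it carries, whatever further decay condition is imposed on them.

\subsubsection{Locality}
Every point of $E\cup E'$ has a neighborhood whose intersection with $E\cup E'$ is a set of uniqueness. Thus uniqueness is not a local property of closed sets. Moreover, for $d=2$ the perfect kernel of the closed set of multiplicity $E\cup E'$ is a set of uniqueness. Both phenomena are excluded on the circle by Bary's theorem.

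\subsection{Open questions}

Our construction leaves the following points unresolved.
\begin{enumerate}
    \item For $d\ge3$, can the set $E'$ in Theorem~\ref{thm:main} be taken countable?
    \item Can the addition of a single point turn a closed set of uniqueness into a set of multiplicity?
    \item Can the curvature assumption be removed from Theorem~\ref{thm:union}?
\end{enumerate}

\section{Preliminaries}

\subsection{The size of the coefficients}

The following inequality comes from the decomposition of the lattice points of a sphere into well-separated clusters of lower dimension.

\begin{theorem}[Connes \cite{Connes}]\label{thm:connes}
    For every nonempty open set $U\subset\T^d$ there is $C_U>0$ such that, for all integers $n\ge0$ and all coefficients $c_k$,
    \begin{equation*}
        \sum_{|k|^2=n}|c_k|^2\le C_U\int_U\Bigl|\sum_{|k|^2=n}c_k\,e(k\cdot x)\Bigr|^2\dd x.
    \end{equation*}
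\end{theorem}

We shall consider series satisfying the hypothesis
\begin{equation}\label{H}\tag{H}
    S_R(x)\to0\ \text{ for all }x\notin\bigcup_{j\ge1}E_j,\qquad\text{where each $E_j$ is closed and has measure zero.}
\end{equation}
Note that the sets $\{S^*\le A\}$ are closed. Under \eqref{H}, these sets, for integer $A$, cover $\T^d$ together with the $E_j$.

\begin{lemma}\label{lem:coeff}
    Assume \eqref{H}. Then $S_R\to0$ in $L^2(B_0)$ for some ball $B_0$, and
    \begin{equation}\label{eq:coeff}
        \sum_{|k|^2=n}|c_k|^2\to0,\qquad\text{hence}\qquad\sum_{|k|\le R}|c_k|^2=o(R^2).
    \end{equation}
    In particular, the $c_k$ are the Fourier coefficients of a pseudofunction $T$.
\end{lemma}

\begin{proof}
    The $E_j$ are nowhere dense, so $S^*$ is bounded on some ball $B_0$ by Baire's theorem. Dominated convergence gives the first assertion. Then apply Theorem~\ref{thm:connes} to $S_{\sqrt n}-S_{\sqrt{n-1}}$.
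\end{proof}

\subsection{Radial averages}

Let $T$ be a distribution with coefficients $c_k$, let $\rho\in C_c^\infty(\R^d)$ be radial, and put $\rho_r=r^{-d}\rho(\cdot/r)$. Viewing $\widehat\rho$ as a function of $|\xi|$, summation by parts gives
\begin{equation*}
    T*\rho_r(x)=-\int_0^\infty S_R(x)\,r\widehat\rho\,'(rR)\dd R.
\end{equation*}
Consequently,
\begin{equation}\label{eq:radial}
    |T*\rho_r(x)|\le C_\rho S^*(x),\qquad\text{and}\qquad S_R(x)\to0\ \implies\ \lim_{r\to0}T*\rho_r(x)=0.
\end{equation}

\subsection{Lattice points and Bessel functions}

Sierpi\'nski's estimate states that the disc $\{|\xi|\le R\}$ of $\R^2$ contains $\pi R^2+O(R^{2/3})$ lattice points, see \cite{IK}. Hence, for $R,L\ge1$,
\begin{equation}\label{eq:sierpinski}
    \#\{k\in\Z^2:R<|k|\le R+1/L\}\lesssim R/L+R^{2/3}.
\end{equation}

The method of stationary phase, applied to Bessel's integral, gives for $j\in\Z$ a decomposition
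\begin{equation}\label{eq:bessel}
    J_j(2\pi s)=\sum_\pm e(\pm s)\,b_j^\pm(s),\qquad|\partial_s^\alpha b_j^\pm(s)|\le C_{\alpha,s_0}(1+|j|)^{C_\alpha}s^{-1/2-\alpha}\quad(s\ge s_0>0).
\end{equation}
The dependence on $j$ is polynomial because $j$ only enters through the amplitude $\exp(ij\theta)$, of which finitely many derivatives are used for each $\alpha$; see \cite[Chapter VIII]{Stein}.

\section{The support of a null series}\label{sec:support}

We need a local version of Bourgain's theorem. As in \cite{Sha57,Bou,AW00}, we pass to a Riemann function $F$ with $\Delta F=T$, and the main point is its continuity. The use of harmonic measure for this purpose is due to Bourgain \cite{Bou}. Here the error term is handled by a telescoping sum of Green energies.

\begin{proposition}\label{prop:local}
    Let $T$ be a distribution on $\T^d$ with $\sum_{|k|\le R}|c_k|^2\lesssim R^2$ for $R\ge1$, and let $K=\supp T$. If $B$ is a ball and $S^*$ is bounded on $K\cap B$, then $T\in L^\infty(B)$.
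\end{proposition}

\begin{proof}
    Treating real and imaginary parts separately, we may assume that $T$ is real. We may also assume $K\ne\emptyset$. Define $F\in L^2_{\mathrm{loc}}(\R^d)$ by
    \begin{equation*}
        F(x)=\frac{c_0|x|^2}{2d}-\sum_{k\ne0}\frac{c_k}{4\pi^2|k|^2}\,e(k\cdot x).
    \end{equation*}
    Then $\Delta F=T$, and we take the harmonic representative of $F$ outside $K$. Fix a radial $\rho\in C_c^\infty(B(0,1))$ with $\rho\ge0$ and $\int\rho=1$, and put $F_r=F*\rho_r$. Thus $F_r(x)=F(x)$ when $\dist(x,K)>r$.

    The radial test function $\sigma(x)=\int_{|x|}^\infty s\rho(s)\dd s$ satisfies $\partial_r\rho_r=r\Delta\sigma_r$, whence $\partial_rF_r=r\,T*\sigma_r$. By \eqref{eq:radial}, $F_r$ converges uniformly on $K\cap B$. We define $F$ there to be the limit, which changes it only on a null set. Then
    \begin{equation}\label{eq:onK}
        |F_r-F|\lesssim r^2\ \text{ on }K\cap B,\qquad\text{and $F|_{K\cap B}$ is continuous.}
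    \end{equation}

    Next, for $0<r<1/2$ and any $r$-separated points $x_i\in B$, the Sobolev embedding on balls of radius $4r$ and Parseval's identity yield
    \begin{equation}\label{eq:gradient}
    \begin{split}
        \sum_ir^d\sup_{B(x_i,3r)}|\nabla F_r|^2&\lesssim\sum_{\alpha=0}^dr^{2\alpha}\int_{B+B(0,2)}|\nabla^{\alpha+1}F_r|^2\\
        &\lesssim1+\sum_{k\ne0}\frac{|c_k|^2}{|k|^2(1+r|k|)}\lesssim\log\frac1r.
    \end{split}
    \end{equation}

    \noindent\textbf{Step 1: a mean value inequality.}
    Suppose that $\overline{B(x_0,s)}\subset B$, that $x_0\notin K$, and that $F\le c$ on $K\cap\overline{B(x_0,s)}$. We claim that
    \begin{equation}\label{eq:submean}
        F(x_0)-c\le\frac1{|B(x_0,s)|}\int_{B(x_0,s)}(F-c)_+.
    \end{equation}
    Fix $t\in(0,s)$, let $D=B(x_0,t)$, and for small $r>0$ let
    \begin{equation*}
        \Omega_r=\{x\in D:\dist(x,K)>2r\}.
    \end{equation*}
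    This open set satisfies the exterior ball condition, so it is regular for the Dirichlet problem. Let $\omega_r$ be its harmonic measure at $x_0$, and $G_r$ its Green function with pole $x_0$, extended by zero. Then $\Delta G_r=\omega_r-\delta_{x_0}$.

    Since $F$ is harmonic near $\overline{\Omega_r}$, we have $F(x_0)=\int F\dd\omega_r$. The restriction of $\omega_r$ to $\partial D$ is at most the normalized surface measure $\tau$ of $\partial D$. The rest of $\omega_r$ lives on
    \begin{equation*}
        \Sigma_r=\{x\in D:\dist(x,K)=2r\}.
    \end{equation*}
    For $x\in\Sigma_r$, we have $F(x)=F_r(x)$. Comparing with a nearest point of $K$, and using \eqref{eq:onK}, we get $F(x)\le c+O(r^2)+2r\sup_{B(x,2r)}|\nabla F_r|$. Choose a maximal $r$-separated family $(x_i)$ in $\Sigma_r$. Then
    \begin{equation}\label{eq:error}
        F(x_0)-c\le\int_{\partial D}(F-c)_+\dd\tau+O(r^2)+2\mathcal E_r,\qquad\mathcal E_r=r\sum_i\omega_r(B(x_i,r))\sup_{B(x_i,3r)}|\nabla F_r|.
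    \end{equation}

    To estimate $\mathcal E_r$, consider $w_r=G_r-G_{4r}\ge0$. It is continuous, harmonic in $\Omega_{4r}$ and zero outside $\Omega_r$, and $\Delta w_r=\omega_r-\omega_{4r}$. By mollification it belongs to $H^1(\R^d)$, and
    \begin{equation*}
        \int|\nabla w_r|^2=\int w_r\dd\omega_{4r}-\int w_r\dd\omega_r=w_r(x_0).
    \end{equation*}
    The ball $B(x_i,2r)$ does not meet $\overline{\Omega_{4r}}$. Testing $\Delta w_r$ against a nonnegative cutoff supported in this ball and equal to one on $B(x_i,r)$ gives
    \begin{equation*}
        \omega_r(B(x_i,r))\lesssim r^{d/2-1}\|\nabla w_r\|_{L^2(B(x_i,2r))}.
    \end{equation*}
    By the Cauchy--Schwarz inequality and \eqref{eq:gradient}, we deduce $\mathcal E_r^2\lesssim w_r(x_0)\log(1/r)$.

    Now take $r_j=4^{-j}$. The sum of the $w_{r_j}$ telescopes, and each $G_r$ is at most the Green function $G_D$ of $D$. Hence, for $j_0$ large,
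    \begin{equation*}
        \sum_{j>j_0}w_{r_j}(x_0)\le(G_D-G_{r_{j_0}})(x_0)<\infty.
    \end{equation*}
    It follows that $\liminf_jj\,w_{r_j}(x_0)=0$, and so $\liminf_j\mathcal E_{r_j}=0$. Thus \eqref{eq:error} gives $F(x_0)-c\le\int_{\partial D}(F-c)_+\dd\tau$. Averaging over $t$ proves \eqref{eq:submean}.

    \smallskip
    \noindent\textbf{Step 2: continuity of $F$ in $B$.}
    Let $p\in K\cap B$ and $c>F(p)$. By \eqref{eq:onK}, the inequality \eqref{eq:submean} holds for all $x_0\notin K$ near $p$ and all $s$ less than some $s_0>0$. Hence $F$ is bounded above near $p$. The same argument for $-F$ shows that it is bounded below.

    Suppose that $\ell=\limsup_{x\to p}F(x)>F(p)$, and take $c\in(F(p),\ell)$. The upper limit is approached along points outside $K$, so \eqref{eq:submean} shows that the mean of $(F-c)_+$ on $B(p,s)$ is at least $\ell-c$ for all small $s$. On the other hand, $(F-c)_+\le\ell-c+o(1)$ on this ball as $s\to0$. Therefore, for each $\epsilon>0$, the proportion of $B(p,s)$ on which $|F-\ell|>\epsilon$ tends to zero. Since $F$ is bounded near $p$, we get $F_s(p)\to\ell$, contradicting \eqref{eq:onK}. So $F$ is upper semicontinuous at $p$, and by symmetry it is continuous there.

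    \smallskip
    \noindent\textbf{Step 3: conclusion.}
    Take $C$ large and let $u=\pm F+C|x|^2$. By \eqref{eq:onK} and the harmonicity of $F$ outside $K$, each $x\in B$ satisfies $u*\rho_r(x)>u(x)$ for all sufficiently small $r$. Thus $u-h$ has no local maximum when $h$ is harmonic. Being continuous, $u$ is subharmonic in $B$. This means that $\pm T+2dC\ge0$ in $B$.
\end{proof}

\begin{proposition}\label{prop:portion}
    Assume \eqref{H}, let $T$ be given by Lemma~\ref{lem:coeff}, and let $K=\supp T$. Every open set meeting $K$ contains a ball $B$ such that $\emptyset\ne K\cap B\subset E_j$ for some $j$. In particular, if $S_R\to0$ outside one closed null set $E$, then $K\subset E$.
\end{proposition}

\begin{proof}
    By Baire's theorem in $K$, the open set contains a ball $B$ such that $K\cap B$ is nonempty and lies either in some $E_j$ or in some $\{S^*\le A\}$. In the latter case, $T\in L^\infty(B)$ by Proposition~\ref{prop:local}. But $T*\rho_r\to0$ almost everywhere by \eqref{eq:radial}. Hence $T=0$ in $B$, which is impossible since $B$ meets $K$.
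\end{proof}

\section{Sufficient conditions for the union theorem}\label{sec:union}

We first improve \eqref{eq:coeff} away from finitely many rational hyperplanes.

\begin{lemma}\label{lem:cone}
    Assume \eqref{H}. There is a finite set $\mathcal M\subset\Z^d\setminus\{0\}$ such that, for every closed cone $\Gamma\subset\R^d$ with $\Gamma\cap m^\perp=\{0\}$ for all $m\in\mathcal M$,
    \begin{equation*}
        \sum_{k\in\Gamma,\ |k|\le R}|c_k|^2=o(R).
    \end{equation*}
\end{lemma}

\begin{proof}
    Take $\phi\in C_c^\infty(B_0)$ with $\widehat\phi(0)=1$, where $B_0$ is given by Lemma~\ref{lem:coeff}. Choose $\mathcal M$ so that
    \begin{equation*}
        \sum_{m\notin\mathcal M\cup\{0\}}(1+|m|)|\widehat\phi(m)|\le\tfrac12.
    \end{equation*}
    Given $\Gamma$, there is $\delta\in(0,1)$ with $|m\cdot\xi|\ge3\delta|\xi|$ for all $\xi\in\Gamma$ and $m\in\mathcal M$. Let $\Gamma'$ be the cone where $|m\cdot\xi|\ge2\delta|\xi|$ for all $m\in\mathcal M$. The weight $v_k=(1+\dist(k,\Gamma))^{-1}$ satisfies $v_k\le(1+|m|)v_{k-m}$, and $v_k\lesssim|k|^{-1}$ outside $\Gamma'$.

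    Let $a_k=c_k\mathbf 1_{R<|k|\le R+\delta}$ and $b=\widehat\phi*a$. By Lemma~\ref{lem:coeff}, $\|a\|_{\ell^2}\lesssim R^{1/2}$ and $\|b\|_{\ell^2}\to0$ as $R\to\infty$. Suppose that $R$ is large, $k\in\Gamma'$ and $R<|k|\le R+\delta$. Then $\bigl||k-m|-|k|\bigr|>\delta$ for $m\in\mathcal M$, so that $a_{k-m}=0$ and
    \begin{equation*}
        a_k=b_k-\sum_{m\notin\mathcal M\cup\{0\}}\widehat\phi(m)a_{k-m}.
    \end{equation*}
    Hence $\|va\|_{\ell^2}\le\|b\|_{\ell^2}+\frac12\|va\|_{\ell^2}+O(R^{-1/2})$, and $\|va\|_{\ell^2}\to0$. Since $v=1$ on $\Gamma$, it remains to sum over consecutive shells of width $\delta$.
\end{proof}

The treatment of hypersurfaces below is a directional form of an argument of Agmon and H\"ormander \cite{AH}.

\begin{proof}[Proof of Theorem~\ref{thm:union}]
    A closed set of positive measure carries a nonzero pseudofunction, namely its indicator function. So all the $E_j$ are null, and a series converging to zero outside their union satisfies \eqref{H}. Suppose that $T\ne0$. Proposition~\ref{prop:portion} provides a ball $B$ with $\emptyset\ne K\cap B\subset E_j$. Multiplying $T$ by a suitable cutoff supported in $B$ gives a nonzero pseudofunction on $E_j$. Thus the second condition holds, and $K\cap B$ lies in a hypersurface $\Sigma$ with non-vanishing Gaussian curvature.

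    Fix $\chi\in C_c^\infty(\R)$ equal to one near the origin. For $m\in\mathcal M$, let $\Sigma_m$ be the set of points at which $m$ is tangent to $\Sigma$. It is closed in $\Sigma$. Since the Gauss map is a local diffeomorphism, it is a submanifold of $\T^d$ of codimension two.

    \smallskip
    \noindent\textbf{Points outside the sets $\Sigma_m$.}
    Suppose that $p\in K\cap B$ belongs to no $\Sigma_m$. Let $q$ be a defining function of $\Sigma$ near $p$. There are a symmetric cone $\Gamma$ as in Lemma~\ref{lem:cone} and a neighborhood $U\subset B$ of $p$ such that $\nabla q(\overline U)$ lies in the interior of $\Gamma$. Let $\psi\in C_c^\infty(U)$, and let $1=\sum_{i\ge0}\beta_i$ be a dyadic partition of unity on $\R$. Since $q=0$ on $K\cap U$, for every $\epsilon\in(0,1)$,
    \begin{equation*}
        \langle T,\psi\rangle=\langle T,\psi\chi(q/\epsilon)\rangle=\sum_{i\ge0}\langle T,g_i\rangle,\qquad g_i=\psi\int\epsilon\widehat\chi(\epsilon\lambda)\beta_i(\lambda)\,e(\lambda q)\dd\lambda.
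    \end{equation*}
    Using $q$ as a coordinate, Plancherel's theorem gives $\|g_i\|_{L^2}\lesssim\epsilon2^{i/2}(1+\epsilon2^i)^{-2}$. If $k\notin\Gamma$, or if $|k|\ge C(1+|\lambda|)$, the $k$-th Fourier coefficient of $\psi e(\lambda q)$ is $O((1+|k|+|\lambda|)^{-M})$ by non-stationary phase. Applying Lemma~\ref{lem:cone} to the frequencies $k\in\Gamma$ with $|k|\lesssim2^i$, we obtain
    \begin{equation*}
        |\langle T,g_i\rangle|\lesssim\gamma_i\frac{\epsilon2^i}{(1+\epsilon2^i)^2}+\epsilon2^{-i},
    \end{equation*}
    where $\gamma_i\to0$ does not depend on $\epsilon$. The sum over $i$ tends to zero with $\epsilon$. Hence $T=0$ in $U$, contradicting $p\in K$.

    \smallskip
    \noindent\textbf{The sets $\Sigma_m$.}
    We now know that $K\cap B$ is covered by the $\Sigma_m$. Shrinking $B$, we may assume that $K\cap B$ is nonempty and contained in one of them, and that the latter is given in $B$ by $q_1=q_2=0$, with independent differentials. For $\psi\in C_c^\infty(B)$, the function $g=\psi\chi(q_1/\epsilon)\chi(q_2/\epsilon)$ satisfies $\|g\|_{L^2}+\epsilon^2\|\Delta g\|_{L^2}\lesssim\epsilon$. Splitting frequencies dyadically above $1/\epsilon$, we find
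    \begin{equation*}
        |\langle T,\psi\rangle|=|\langle T,g\rangle|\lesssim\sum_{i\ge0}\epsilon4^{-i}\Bigl(\sum_{|k|\le2^i/\epsilon}|c_k|^2\Bigr)^{1/2}.
    \end{equation*}
    By \eqref{eq:coeff}, this tends to zero with $\epsilon$. So $T=0$ in $B$, a contradiction.
\end{proof}

\section{Conical waves}\label{sec:waves}

Let $I=(\frac1{10},\frac3{10})$. For $z\in Z$ and $\eta\in\Q^{d-2}$, put
\begin{equation*}
    \mathcal A_z=\{x'\in\T^2:|x'-z|\in I\},\qquad\Phi_{z,\eta}(x)=|x'-z|+\eta\cdot y.
\end{equation*}
If $\lambda\in\R$ and $\lambda\eta\in\Z^{d-2}$, then $e(\lambda\Phi_{z,\eta})$ is a smooth function on $\mathcal A_z\times\T^{d-2}$. We call it a conical wave with axis $\{z\}\times\T^{d-2}$.

\subsection{Partial sums away from the axis}

We begin in dimension two.

\begin{lemma}\label{lem:plane}
    Let $a\in C_c^\infty(\mathcal A_z)$, $|\lambda|\ge1$ and $g(x')=a(x')\,e(\lambda|x'-z|)$. For every $\delta>0$,
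    \begin{align}
        |\widehat g(k)|&\lesssim|\lambda|^{-1/2}\bigl(1+\bigl||k|-|\lambda|\bigr|\bigr)^{-M},&&k\in\Z^2,\label{eq:plane1}\\
        \sup_R|S_Rg(x')|&\lesssim|\lambda|^{1/6},&&\dist(x',z)\ge\delta.\label{eq:plane2}
    \end{align}
    The constants are bounded by a multiple of a $C^n$ norm of $a$, where $n$ and the multiple depend only on $M$ and $\delta$.
\end{lemma}

\begin{proof}
    Translate $z$ to the origin, regard $g$ as a function on $\R^2$, and expand $a=\sum_ja_j(r)\exp(ij\theta)$ in polar coordinates. At the point with polar coordinates $(s,\vartheta)$,
    \begin{equation*}
        \widehat g=\sum_j(-i)^j\exp(ij\vartheta)H_j(s),\qquad H_j(s)=2\pi\int_Ia_j(r)\,e(\lambda r)J_j(2\pi sr)\,r\dd r.
    \end{equation*}
    For $s\ge1$, inserting \eqref{eq:bessel} and integrating by parts in $r$ gives
    \begin{equation}\label{eq:H}
        |\partial_s^\alpha H_j(s)|\lesssim(1+|j|)^{-M}s^{-1/2}\bigl(1+\bigl|s-|\lambda|\bigr|\bigr)^{-M},\qquad\alpha\le2.
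    \end{equation}
    For $s\le1$, we have $\widehat g=O(|\lambda|^{-M})$ by non-stationary phase. This proves \eqref{eq:plane1}, and also \eqref{eq:plane2} for $R\le3$.

    Let $R>3$ and $L=|\lambda|^{1/3}$. Choose $\zeta\in C_c^\infty((1,R+1/L))$ with values in $[0,1]$, equal to one on $[2,R]$, and such that $\|\zeta'\|_{L^1}\lesssim1$ and $\|\zeta''\|_{L^1}\lesssim L$. By \eqref{eq:sierpinski} and \eqref{eq:plane1},
    \begin{equation*}
        \Bigl|S_Rg(x')-\sum_k\zeta(|k|)\widehat g(k)\,e(k\cdot x')\Bigr|\lesssim1+\frac{R/L+R^{2/3}}{|\lambda|^{1/2}(1+|R-|\lambda||)}\lesssim|\lambda|^{1/6}.
    \end{equation*}
    By the Poisson formula, the smoothed sum equals $\sum_{\nu\in\Z^2}W(x'+\nu)$, where, for $v\in\R^2$ with argument $\theta$,
    \begin{equation*}
        W(v)=2\pi\sum_j\exp(ij\theta)\int\zeta(s)H_j(s)J_j(2\pi s|v|)\,s\dd s.
    \end{equation*}
    All the points $v=x'+\nu$ satisfy $|v|\ge\delta$. By \eqref{eq:bessel} and \eqref{eq:H}, the function $s\mapsto sH_j(s)b_j^\pm(s|v|)$ and its first two derivatives are
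    \begin{equation*}
        O\Bigl(|v|^{-1/2}(1+|j|)^{-2}\bigl(1+\bigl|s-|\lambda|\bigr|\bigr)^{-2}\Bigr).
    \end{equation*}
    Integrating by parts once or twice against $e(\pm s|v|)$, we get $|W(v)|\lesssim|v|^{-3/2}\min(1,L/|v|)$. The sum over $\nu$ is $O(L^{1/2})=O(|\lambda|^{1/6})$.
\end{proof}

\begin{lemma}\label{lem:away}
    Let $f\in C_c^\infty(\mathcal A_z\times\T^{d-2})$ and $\delta>0$. For $|\lambda|\ge1$ with $\lambda\eta\in\Z^{d-2}$, put $g=f\,e(\lambda\Phi_{z,\eta})$ and $\Lambda=|\lambda|\sqrt{1+|\eta|^2}$. Then $\|\widehat g\|_{\ell^\infty}\lesssim|\lambda|^{-1/2}$. Moreover, if $f(x)=0$ and $\dist(x',z)\ge\delta$, then
    \begin{equation*}
        |S_Rg(x)|\lesssim\min\bigl(|\lambda|^{1/6},\ |\lambda|^{1/2}(1+|R-\Lambda|)^{-M}\bigr).
    \end{equation*}
\end{lemma}

\begin{proof}
    Write $f=\sum_mf_m(x')e(m\cdot y)$. Every $C^n$ norm of $f_m$ decays rapidly in $m$. On the $m$-th term of $g$, the operator $S_R$ acts as the two-dimensional partial sum of radius $(R^2-|m+\lambda\eta|^2)^{1/2}$, or as zero if $R<|m+\lambda\eta|$. Summing \eqref{eq:plane2} over $m$ gives the bound $|\lambda|^{1/6}$.

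    By \eqref{eq:plane1}, for $(k,m)\in\Z^2\times\Z^{d-2}$,
    \begin{equation*}
        |\widehat g(k,m)|\lesssim|\lambda|^{-1/2}\bigl(1+\bigl||k|-|\lambda|\bigr|+|m-\lambda\eta|\bigr)^{-M}.
    \end{equation*}
    Since $\bigl||(k,m)|-\Lambda\bigr|\le\bigl||k|-|\lambda|\bigr|+|m-\lambda\eta|$, summing absolute values shows that $S_Rg-\mathbf 1_{R>\Lambda}\,g$ is $O(|\lambda|^{1/2}(1+|R-\Lambda|)^{-M})$. Finally, $g(x)=0$ whenever $f(x)=0$.
\end{proof}

\subsection{Focusing on the axis}

The normal to the wave front through a point $(x',y)$ with $|x'-z|=r$ meets the axis at $(z,y-r\eta)$. The next lemma says that bounded partial sums near this focus make $T$ almost orthogonal to the wave.

\begin{lemma}\label{lem:focus}
    Let $T$ be a distribution with bounded Fourier coefficients, such that $S^*$ is bounded on $\{z\}\times U$ for some nonempty open set $U\subset\T^{d-2}$. Let $\phi\in C_c^\infty(I\times\T^{d-2})$ be supported in a ball of radius $\frac1{10}$, and assume that $y-r\eta\in U$ for all $(r,y)\in\supp\phi$. Then, for $|\lambda|\ge1$ with $\lambda\eta\in\Z^{d-2}$,
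    \begin{equation}\label{eq:focus}
        \bigl|\bigl\langle T,\phi(|x'-z|,y)\,e(\lambda\Phi_{z,\eta})\bigr\rangle\bigr|\lesssim|\lambda|^{-1/2}.
    \end{equation}
\end{lemma}

\begin{remark}
    If $d=2$, the assumption on $S^*$ is just $S^*(z)<\infty$, and the last step of the proof is not needed.
\end{remark}

\begin{proof}
    By complex conjugation we may assume $\lambda>0$, and we may also assume that $\lambda$ is large. Regard $\phi$ as a function on $I\times\R^{d-2}$. The pairing in \eqref{eq:focus} equals $\sum_{k,m}c_{k,m}e(k\cdot z)A(|k|,m)$, where, for $s\ge0$ and $m\in\R^{d-2}$,
    \begin{equation*}
        A(s,m)=2\pi\iint\phi(r,y)\,e\bigl(\lambda r+(m+\lambda\eta)\cdot y\bigr)J_0(2\pi sr)\,r\dd r\dd y.
    \end{equation*}
    Let $\theta$ be a smooth function supported in the unit ball of $\R^{d-1}$ and equal to one near the origin, and define
    \begin{equation*}
        A_0(s,m)=2\pi\,\theta\Bigl(\frac{s-\lambda}{\sqrt\lambda},\frac{m+\lambda\eta}{\sqrt\lambda}\Bigr)\iint\phi(r,y)\,e\bigl((\lambda-s)r+(m+\lambda\eta)\cdot y\bigr)b_0^-(sr)\,r\dd r\dd y.
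    \end{equation*}
    By \eqref{eq:bessel} and integration by parts in $(r,y)$, the term containing $b_0^+$ and the region where $\theta\ne1$ are negligible: $\sum_{k,m}|(A-A_0)(|k|,m)|\lesssim\lambda^{-M}$. For the same reason,
    \begin{equation}\label{eq:A0}
        |\partial_sA_0(s,m)|\lesssim\lambda^{-1/2}\bigl(1+|s-\lambda|+|m+\lambda\eta|\bigr)^{-M}.
    \end{equation}

    We now use the full radius as a variable. Put $A_1(R,m)=A_0(s,m)$ with $s=\sqrt{R^2-|m|^2}$, and $A_1=0$ for $R\le|m|$. This function is smooth, and on its support $|R-\Lambda|\le\sqrt\lambda$ and $\partial_Rs=R/s\lesssim1$, where $\Lambda=\lambda\sqrt{1+|\eta|^2}$. Set
    \begin{equation*}
        \mathcal K(R,v)=\sum_{m\in\Z^{d-2}}\partial_RA_1(R,m)\,e(-m\cdot v),\qquad v\in\T^{d-2}.
    \end{equation*}
    Integrating first in $v$ and then in $R$, we find
    \begin{equation}\label{eq:repr}
        \sum_{k,m}c_{k,m}e(k\cdot z)A_0(|k|,m)=-\int_0^\infty\int_{\T^{d-2}}S_R(z,v)\,\mathcal K(R,v)\dd v\dd R.
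    \end{equation}
    By \eqref{eq:A0}, $|\mathcal K(R,v)|\lesssim\lambda^{-1/2}(1+|R-\Lambda|)^{-2}$. Thus the points $v\in U$ contribute $O(\lambda^{-1/2})$ to \eqref{eq:repr}.

    Since $|S_R|\lesssim R^d$ everywhere, it remains to show that $\mathcal K(R,v)=O(\lambda^{-M})$ for $v\notin U$. Represent $v$ in $[0,1)^{d-2}$. By the Poisson formula, $\mathcal K(R,v)$ is a sum over $\nu\in\Z^{d-2}$, and an integral over $(r,y)\in\supp\phi$, of expressions
    \begin{equation*}
        \int_{\R^{d-2}}p(m)\,e\bigl(m\cdot(y-v-\nu)-r\sqrt{R^2-|m|^2}\bigr)\dd m.
    \end{equation*}
    Here $p$ is supported where $|m+\lambda\eta|\le\sqrt\lambda$ and $|s-\lambda|\le\sqrt\lambda$, and $|\partial^\alpha p|\lesssim\lambda^{-|\alpha|/2}$ uniformly in $R,r,y$. The gradient of the phase is
    \begin{equation*}
        y-v-\nu+\frac{rm}s=(y-r\eta)-v-\nu+O(\lambda^{-1/2}).
    \end{equation*}
    Its norm is $\gtrsim1+|\nu|$, since $y-r\eta$ stays in a compact subset of $U$ and $v\notin U$. The derivatives of the phase of order $|\alpha|\ge2$ are $O(\lambda^{1-|\alpha|})$. Each integration by parts therefore gains a factor $\lambda^{-1/2}(1+|\nu|)^{-1}$, which proves the required bound.
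\end{proof}

\section{The counterexample}\label{sec:example}

Let $Q=D\times\T^{d-2}$, where $D$ is the closed disc with center $(\frac15,0)$ and radius $\frac1{100}$. By \eqref{eq:Z}, the set $Q$ is disjoint from $E'$, and $D\subset\mathcal A_z$ for all $z\in Z$.

The set $E$ will be obtained from $Q$ by two operations. The first removes thin periodic gaps, as in Zygmund's construction of sets of uniqueness for series with decaying coefficients \cite[Chapter IX]{Zyg}. The second is a step of Menshov's type, which only serves to make the measure of $E$ zero.

\subsection{The two operations}

For $f\in C^\infty(\T^d)$ supported in $Q$ and $\delta>0$, we measure perturbations of $f$ by
\begin{equation*}
    \|g\|_{f,\delta}=\|\widehat g\|_{\ell^\infty}+\sup\bigl\{|S_Rg(x)|:R\ge0,\ f(x)=0,\ \dist(x',Z)\ge\delta\bigr\},
\end{equation*}
an empty supremum being zero. Fix $\chi\in C_c^\infty((-2,2))$ with values in $[0,1]$ and equal to one on $[-1,1]$. For an integer $N>16$, the function
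\begin{equation*}
    \chi_N(t)=\sum_{n\in\Z}\chi\bigl(\sqrt N(t-n)\bigr)=\frac1{\sqrt N}\sum_{l\in\Z}\widehat\chi\Bigl(\frac l{\sqrt N}\Bigr)e(lt)
\end{equation*}
takes values in $[0,1]$, and equals one when $\dist(t,\Z)\le N^{-1/2}$.

\begin{lemma}[Removing conical gaps]\label{lem:gaps}
    Fix $f$ and $\delta$ as above, $z\in Z$ and $\eta\in\Q^{d-2}$. For integers $N>16$ with $N\eta\in\Z^{d-2}$,
    \begin{equation*}
        \|f\chi_N(N\Phi_{z,\eta})\|_{f,\delta}\lesssim N^{-1/4}.
    \end{equation*}
\end{lemma}

\begin{proof}
    Expand $\chi_N$ in its Fourier series. The term $l=0$ contributes $O(N^{-1/2})$, since $\widehat f\in\ell^1$. To the other terms we apply Lemma~\ref{lem:away} with $\lambda=lN$. The coefficients of $\chi_N$ have bounded $\ell^1$ norm, so these terms contribute $O(N^{-1/2})$ to each Fourier coefficient.

    Now fix $R$. The radii $\Lambda_l=|l|N\sqrt{1+|\eta|^2}$ satisfy $|R-\Lambda_l|<N/2$ for at most two values of $l$. These contribute to the partial sum at most a constant times
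    \begin{equation*}
        N^{-1/2}\sup_l\Bigl|\widehat\chi\Bigl(\frac l{\sqrt N}\Bigr)\Bigr||lN|^{1/6}\lesssim N^{-1/2}\bigl(N^{3/2}\bigr)^{1/6}=N^{-1/4}.
    \end{equation*}
    By the second bound of Lemma~\ref{lem:away}, all the other terms together contribute $O(N^{3/4-M})$.
\end{proof}

\begin{lemma}[Reducing the measure]\label{lem:thin}
    For $f$ and $\delta$ as above and $\epsilon\in(0,1)$, there is a smooth function $h\ge0$ on $\T^d$ with $|\supp h|\le\epsilon$ and $\|f(h-1)\|_{f,\delta}\le\epsilon$.
\end{lemma}

\begin{proof}
    Given an integer $J\ge1$, take $h_0\in C^\infty(\T)$, nonnegative, of mean one, and supported in an interval of length $\epsilon/J$. Let
    \begin{equation*}
        h(x)=\frac1J\sum_{j=1}^Jh_0(N^jx_1)=1+\sum_{l\ne0}\gamma_l\,e(lx_1).
    \end{equation*}
    Then $|\supp h|\le\epsilon$. For $l\ne0$, at most one of the integers of the form $l/N^j$ has absolute value less than $N$. So $\sup_{l\ne0}|\gamma_l|\le2/J$ when the integer $N$ is large. If $f(x)=0$, then
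    \begin{equation*}
        \bigl|S_R\bigl(f\,e(lx_1)\bigr)(x)\bigr|\le\sum_{|k|\ge|R-|l||}|\widehat f(k)|\lesssim\bigl(1+\bigl|R-|l|\bigr|\bigr)^{-2}.
    \end{equation*}
    Summing over $l$, and using $\widehat f\in\ell^1$ for the Fourier coefficients, we get $\|f(h-1)\|_{f,\delta}\le C_f/J$. It suffices to take $J$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $(z_j,\eta_j)_{j\ge1}$ be a sequence in which every element of $Z\times\Q^{d-2}$ appears infinitely often, and write $\Phi_j=\Phi_{z_j,\eta_j}$. Start from a smooth probability density $f_0$ supported in $Q$. Applying Lemma~\ref{lem:gaps} and then Lemma~\ref{lem:thin}, we define inductively
\begin{equation*}
    f_j=f_{j-1}\bigl(1-\chi_{N_j}(N_j\Phi_j)\bigr)h_j\ge0,
\end{equation*}
in such a way that
\begin{equation}\label{eq:induction}
    N_j\ge j,\qquad N_j\eta_j\in\Z^{d-2},\qquad|\supp f_j|\le2^{-j},\qquad\|f_j-f_{j-1}\|_{f_{j-1},1/j}\le2^{-j-1}.
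\end{equation}
Here we used that the zero set can only grow at each operation. Put
\begin{equation*}
    E=\bigcap_{j\ge0}\supp f_j.
\end{equation*}
This is a compact null subset of $Q$, and by construction
\begin{equation}\label{eq:avoid}
    \dist\bigl(N_j\Phi_j(x),\Z\bigr)\ge N_j^{-1/2}\qquad\text{for all }x\in E\text{ and }j\ge1.
\end{equation}

\smallskip
\noindent\textbf{The set $E\cup E'$ is a set of multiplicity.}
By \eqref{eq:induction}, the Fourier coefficients of $f_j$ converge. Hence $f_j\dd x$ converges weakly to a positive measure $\mu$, which is supported in $E$ and has mass at least $\frac12$. Let $x\notin E\cup E'$. For all large $J$, we have $\dist(x',Z)\ge1/J$ and $f_j(x)=0$ for $j\ge J$. By \eqref{eq:induction} again,
\begin{equation*}
    |S_R\mu(x)|\le|S_Rf_J(x)|+\sum_{j>J}2^{-j-1}.
\end{equation*}
Since $f_J$ is smooth, $S_Rf_J(x)\to f_J(x)=0$. Letting $R\to\infty$ and then $J\to\infty$, we obtain $S_R\mu(x)\to0$. Dividing $\mu$ by its mass gives the required probability measure.

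\smallskip
\noindent\textbf{The set $E'$ is a set of uniqueness.}
For a distribution supported on $\{z\}\times\T^{d-2}$ and a fixed $m$, the function $k\mapsto c_{k,m}e(k\cdot z)$ is a polynomial. It cannot tend to zero unless it vanishes, so this set carries no nonzero pseudofunction. As $Z$ is countable, Theorem~\ref{thm:union} applies. We also note that $E'$ itself carries no nonzero pseudofunction: every nonempty closed subset of $Z$ has an isolated point, near which one can localize.

\smallskip
\noindent\textbf{The set $E$ is a set of uniqueness.}
Consider a series with $S_R\to0$ outside $E$. By Lemma~\ref{lem:coeff} and Proposition~\ref{prop:portion}, it is the Fourier series of a pseudofunction $T$ supported in $E$. We claim that
\begin{equation}\label{eq:means}
    \bigl\langle T,\phi(|x'-z|,y)\bigr\rangle=0\qquad\text{for all }z\in Z\text{ and }\phi\in C_c^\infty(I\times\T^{d-2}).
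\end{equation}

Fix $z\in Z$. The series converges at every point of $\{z\}\times\T^{d-2}$. By Baire's theorem, $S^*$ is bounded on $\{z\}\times U$ for some nonempty open set $U$. Given $(r_0,y_0)\in I\times\T^{d-2}$, choose $\eta\in\Q^{d-2}$ with $y_0-r_0\eta\in U$. By a partition of unity, it is enough to prove \eqref{eq:means} for $\phi$ supported so close to $(r_0,y_0)$ that Lemma~\ref{lem:focus} applies.

Let $\kappa\in C_c^\infty((-1,1))$ have integral one, and put
\begin{equation*}
    \kappa_N(t)=\sqrt N\sum_{n\in\Z}\kappa\bigl(\sqrt N(t-n)\bigr)=1+\sum_{l\ne0}\widehat\kappa\Bigl(\frac l{\sqrt N}\Bigr)e(lt).
\end{equation*}
Take $N=N_j$, where $(z_j,\eta_j)=(z,\eta)$. By \eqref{eq:avoid}, the support of $\phi(|x'-z|,y)\kappa_N(N\Phi_{z,\eta})$ is disjoint from $E$, so $T$ annihilates this function. Lemma~\ref{lem:focus} then gives
\begin{equation*}
    \bigl|\bigl\langle T,\phi(|x'-z|,y)\bigr\rangle\bigr|\lesssim\sum_{l\ne0}\Bigl|\widehat\kappa\Bigl(\frac l{\sqrt N}\Bigr)\Bigr||lN|^{-1/2}\lesssim N^{-1/4}.
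\end{equation*}
There are infinitely many such $j$, and \eqref{eq:means} follows.

We finish with the polynomial argument used for injectivity sets of circular means, see \cite{AQ}. For $m\in\Z^{d-2}$, define a distribution $T_m$ on $\R^2$, supported in $D$, by $\langle T_m,a\rangle=\langle T,a(x')e(-m\cdot y)\rangle$. For each integer $n\ge0$, the polynomial
\begin{equation*}
    P(z)=\bigl\langle T_m,|x'-z|^{2n}\bigr\rangle,\qquad z\in\R^2,
\end{equation*}
vanishes on $Z$ by \eqref{eq:means}. If $P$ were nonzero, dividing it by a power of the second variable would give a nonzero polynomial $p$ in one variable with $p(1/j)=O(\exp(-j))$, which is absurd. So $P=0$ for all $n$. Summing the exponential series, we see that the convolution of $T_m$ with $\exp(-|\cdot|^2)$ vanishes on $\R^2$. Taking Fourier transforms gives $T_m=0$. This holds for every $m$, and therefore $T=0$. \qed

\end{document}
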